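# A Wegner estimate that is uniform in the disorder strength, with applications to the density of states and the spectral shift function

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wegner's estimate bounds the density of states $n_\lambda$ of the Anderson model $H_0+\lambda V$ by a constant times $1/\lambda$. We remove this divergence at weak disorder. In dimensions $d\ge3$ we prove $n_\lambda(E)\le n_0(E)+C\lambda^\kappa$ on every bounded energy interval. The same holds in dimension two away from the three critical energies. The result covers uniform and Gaussian potentials and needs no information on the spectral type. For smooth single-site densities, the matching lower bound holds outside a set of energies of measure $\exp(-\lambda^{-\kappa})$, and we obtain a corresponding upper bound for the averaged spectral shift function. The proofs rest on a dimension-free inequality for an arbitrary matrix with independent diagonal noise, which controls the density of states by its average over an energy window of length $\lambda^2$.

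## 1. Introduction

We consider the Anderson model $H=H_0+\lambda V$ on $\mathbb Z^d$ with a small coupling constant $\lambda$. Our goal is to show that its density of states $n_\lambda$ stays bounded as $\lambda\downarrow0$, with the free density of states $n_0$ as the sharp bound. These results are stated in Section 3.2.

The classical estimate $n_\lambda\le C/\lambda$ of Wegner [We] makes no use of the kinetic energy. Formal perturbation theory predicts $n_\lambda\approx n_0$ instead. The difficulty is that the density of states involves arbitrarily fine energy resolution, that is, arbitrarily long times. On these scales the eigenfunctions of $H$ need not resemble those of $H_0$.

In one dimension the problem can be treated with transfer matrices [CK]. In higher dimensions, the *integrated* density of states is Hölder continuous uniformly in $\lambda$, with exponents below one [Sc, HKS, FH1]. The resolvent is under control at a distance slightly smaller than $\lambda^2$ from the real axis [Po, BDH]. Cauchy potentials are exactly solvable, and Fischer and Hasler [FH2] recently proved a uniform bound for a certain dense set of single-site distributions. Wegner estimates of the correct order are also known when the noise is a full Gaussian matrix [APSSS]. The recent preprints [O1, O2] concern the spectral type, and we do not use them. To our knowledge, boundedness of $n_\lambda$ across the band was open in every dimension $d\ge2$ for both the uniform and the Gaussian law. Theorem 3.5 settles this question.

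Our starting point was the work of Dietlein, Gebert and Müller [DGM] on local perturbations of continuum random Schrödinger operators. In the region of complete localisation, they show that a sign-definite perturbation causes Anderson orthogonality precisely when the spectral shift function is non-zero. They also deduce positivity of the averaged spectral shift function from positivity of the density of states. One would like to know the size of these two quantities without assuming localisation. Corollary 3.7 bounds the averaged spectral shift function of a weak impurity on the lattice by its free value, to leading order.

The main technical estimate is Theorem 3.1. It says that the expected logarithm of the modulus of a determinant is semi-concave under a shift of the diagonal, up to an integrable singularity. For the proof we regard the columns of the resolvent as points of projective space, and we give each point a charge, the logarithmic derivative of the single-site density. The expected logarithmic energy of these charges is exactly the second derivative in question. Positivity of the energy then bounds it by the self-energies, as in Onsager's electrostatic lemma [On]. The argument uses neither geometry nor ergodicity.

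Two questions remain open. We do not obtain the lower bound at every energy. Moreover, our argument needs single-site potentials of rank one, so it does not cover the alloy-type operators of [DGM].

## 2. The model

We study the random operator

$$H:=H_0+\lambda V,\qquad V:=\sum_{k\in\mathbb Z^d}\omega_k\,|e_k\rangle\langle e_k|$$

on $\ell^2(\mathbb Z^d)$, where $(e_k)$ is the standard basis and $0<\lambda\le1$. The assumptions are as follows.

**(K)** The kinetic energy is $(H_0\psi)(x):=-\sum_{y:\,|y-x|_1=1}\psi(y)$.

**(V1)** The $\omega_k$ are independent and identically distributed, with mean zero and variance one. There is $c_0$ such that $\mathbb E[e^{t\omega_0}]\le e^{c_0t^2}$ for all $t\in\mathbb R$.

**(V2)** The single-site distribution has a Lebesgue density $\rho$ of bounded variation.

For $z=E+i\eta$ with $\eta>0$ we write $G(z):=(H-z)^{-1}$ and $m(z):=\mathbb E[G_{00}(z)]$. The corresponding objects for $H_0$ are $G^0(z)$ and $m_0(z)$. The *density of states* $n_\lambda$ is the Lebesgue density of the measure $J\mapsto\mathbb E\langle e_0,1_J(H)e_0\rangle$. Thus $\pi n_\lambda(E)=\lim_{\eta\downarrow0}\operatorname{Im}m(E+i\eta)$ for a.e. $E$.

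The same definitions on the torus $\mathbb Z^d/L\mathbb Z^d$ give $H_L$, $G^L$, $m_L$ and $n_{\lambda,L}$. As $L\to\infty$, the functions $m_L$ converge to $m$ locally uniformly, and $n_{\lambda,L}$ converges to $n_\lambda$ weakly as a measure. We write $|x|$ for the supremum norm on $\mathbb Z^d$.

We use two standard facts [AW], both valid on $\mathbb Z^d$ and on the torus. The first is spectral averaging,

$$\int_{\mathbb R}dt\,\big\langle e_0,1_J\big(H+t|e_0\rangle\langle e_0|\big)e_0\big\rangle=|J|. \tag{2.1}$$

It shows that the above densities exist and are bounded by $\|\rho\|_\infty/\lambda$. The second is the Combes–Thomas estimate

$$|G_{xy}(E+i\eta)|\le2\eta^{-1}e^{-c\eta|x-y|},\qquad0<\eta\le1, \tag{2.2}$$

which holds for every real potential with $c=c(d)>0$.

**Definition 2.1 (Width).** The *width* of a locally absolutely continuous probability density $\varrho$ is

$$\sigma(\varrho):=\Big(\int_{\{\varrho>0\}}|\varrho'/\varrho|^4\,\varrho\Big)^{-1/4}.$$

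For all other densities we set $\sigma(\varrho):=0$.

**Remark 2.2.** Multiplying a random variable by $\lambda$ multiplies its width by $\lambda$. The standard Gaussian has width $3^{-1/4}$. The uniform density satisfies (V2) but has width zero.

## 3. Results

The estimate of Subsection 3.1 underlies the applications in the two subsections that follow it.

### 3.1. A comparison estimate for matrices with diagonal noise

For a matrix $K$ we set $\operatorname{Im}K:=(K-K^*)/2i$.

**Theorem 3.1.** *Let $K$ be a complex $N\times N$ matrix with $\operatorname{Im}K\le0$. Let $v_1,\dots,v_N$ be independent real random variables whose densities have width at least $\sigma>0$. For $\eta>0$ put*

$$G:=(K+\operatorname{diag}(v)-i\eta)^{-1},\qquad y(\eta):=N^{-1}\,\mathbb E[\operatorname{Im}\operatorname{Tr}G].$$

*(i) For every $\eta>0$,*

$$\frac1N\sum_{j\ne k}\operatorname{Re}\mathbb E[G_{jk}G_{kj}]\ge-\frac{25}{\sigma^2}\,\ln\Big(7+\frac{6\sigma^2y(\eta)}{\eta}\Big), \tag{3.1}$$

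$$\frac1N\sum_k\big|\mathbb E[G_{kk}^2]\big|\le\frac1\sigma\Big(\frac{y(\eta)}\eta\Big)^{1/2}. \tag{3.2}$$

*(ii) For all $0<\varepsilon<\eta$,*

$$\sqrt{y(\varepsilon)}\le\sqrt{y(\eta)}+34\,\frac{\sqrt\eta}{\sigma}. \tag{3.3}$$

**Remarks 3.2.** (i) If $\sigma(\rho)>0$, we may apply the theorem to $H_L-E$ and let $L\to\infty$. This gives

$$\sqrt{\pi n_\lambda(E)}\le\sqrt{\operatorname{Im}m(E+i\eta)}+\frac{34\sqrt\eta}{\lambda\,\sigma(\rho)} \tag{3.4}$$

for a.e. $E$ and all $\eta>0$. The choice $\eta=\lambda$ and the trivial bound $\operatorname{Im}m\le1/\eta$ recover Wegner's estimate up to a constant. The new point is that the last term is already bounded for $\eta=\lambda^2$.

(ii) Suppose the noise is replaced by a freely independent semicircular element of variance $\lambda^2$. Then subordination [Bi] yields $\operatorname{Re}m'\ge-1/(2\lambda^2)$. Inequality (3.1) is a counterpart for diagonal noise which requires no self-averaging.

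The next corollary bounds the density of states in terms of the unperturbed matrix alone.

**Corollary 3.3.** *Let $K$ be a Hermitian $N\times N$ matrix, and assume (V1) and $\sigma(\rho)>0$. Let $n$ be the density of the normalised mean eigenvalue distribution of $K+\lambda\operatorname{diag}(\omega_1,\dots,\omega_N)$. Define*

$$g(z):=\Big(\frac1N\sum_k\langle e_k,|K-z|^{-1}e_k\rangle^2\Big)^{1/2}.$$

*Then, with a constant depending only on $\sigma(\rho)$,*

$$n(E)\le C\inf_{\eta>0}\big(g(E+i\eta)+\eta/\lambda^2\big)\qquad\text{for a.e. }E.$$

**Remark 3.4.** For the Anderson model with $\sigma(\rho)>0$ and small $\lambda$, the corollary gives $\|n_\lambda\|_\infty\le C\lambda^{-2/3}$ if $d=1$, and $\|n_\lambda\|_\infty\le C(\ln\lambda)^2$ if $d=2$. These bounds include the van Hove singularities.

### 3.2. Application 1: The density of states at weak disorder

Let $d\ge2$. We call a compact interval $I\subset\mathbb R$ *admissible* if $d\ge3$, or if $d=2$ and $I\cap\{-4,0,4\}=\emptyset$. The function $n_0$ is continuous on admissible intervals. We set $\kappa:=1/(756d)$ and make no attempt to optimise this exponent.

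**Theorem 3.5.** *Assume (K), (V1) and (V2), and let $I$ be admissible. There is a constant $C$, depending only on $d$, $\rho$ and $I$, with the following properties.*

*(i) For all $\lambda\in(0,1]$,*

$$n_\lambda(E)\le n_0(E)+C\lambda^\kappa\qquad\text{for a.e. }E\in I. \tag{3.5}$$

*Moreover, the Wegner estimate*

$$\mathbb E\big[\operatorname{Tr}1_J(H_L)\big]\le L^d\int_JdE\,\big(n_0(E)+C\lambda^\kappa\big) \tag{3.6}$$

*holds for all $L\ge\lambda^{-4}$ and all Borel sets $J\subseteq I$.*

*(ii) If in addition $\sigma(\rho)>0$, then for all sufficiently small $\lambda$,*

$$\big|\{E\in I:\ |n_\lambda(E)-n_0(E)|>C\lambda^\kappa\}\big|\le\exp(-\lambda^{-\kappa}).$$

**Remarks 3.6.** (i) For $d\ge3$ and bounded potentials, such as the uniform one, a single admissible interval contains the spectrum for all $\lambda\le1$. Hence the integrated density of states is Lipschitz continuous on $\mathbb R$, with a constant independent of $\lambda$.

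(ii) Since $n_\lambda\to n_0$ weakly, the term $n_0$ in (3.5) cannot be replaced by a smaller function. Weak convergence and (3.5) together give $n_\lambda\to n_0$ in $L^q(I)$ for every $1\le q<\infty$, also when $\sigma(\rho)=0$.

### 3.3. Application 2: The spectral shift function

Let $H^\tau:=H+\tau|e_0\rangle\langle e_0|$ with $\tau>0$. We denote the spectral shift function of this pair by $\xi(\,\cdot\,,H,H^\tau)$, with the sign chosen so that $\xi\ge0$.

**Corollary 3.7.** *Under the assumptions of Theorem 3.5(ii) there is $C$ such that for all $\lambda\in(0,1]$ and $0<\tau\le\lambda^{3/2}$,*

$$\mathbb E[\xi(E,H,H^\tau)]\le\tau\,\big(n_0(E)+C\lambda^\kappa\big)\qquad\text{for a.e. }E\in I.$$

**Remark 3.8.** Spectral averaging alone gives $\tau\|\rho\|_\infty/\lambda$. At almost every energy outside the absolutely continuous spectrum, $\xi$ takes only the values $0$ and $1$. There the corollary bounds $\mathbb P[\xi\ne0]$. This is the event that [DGM] identify with Anderson orthogonality in their setting.

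## 4. Proofs of the results from Section 3.1

### 4.1. Proof of Theorem 3.1

We fix $\eta>0$ and write $A:=K+\operatorname{diag}(v)-i\eta$, so that $G=A^{-1}$. Since $\operatorname{Im}G=G^*(-\operatorname{Im}A)G\ge\eta G^*G$, we have

$$\frac1N\sum_k\mathbb E\|Ge_k\|^2\le\frac{y(\eta)}\eta. \tag{4.1}$$

We abbreviate $x:=\sigma^2y(\eta)/\eta$ and denote the density of $v_k$ by $\varrho_k$.

*Step 1: A Gram matrix.* Let $u_1,\dots,u_N$ be independent of each other and of $v$, with density $\chi(u):=\frac52(1-|u|)^4$ on $[-1,1]$. We set $U:=\operatorname{diag}(u)$ and

$$M:=2(A+\sigma U)^*(A+\sigma U)+2\sigma^2,\qquad\Gamma:=G^*MG.$$

Because $\|U\|\le1$, we have $A^*A\le M\le4A^*A+6\sigma^2$. Therefore

$$1\le\Gamma\le4+6\sigma^2G^*G \tag{4.2}$$

as matrices. The purpose of the auxiliary variables is that $M$ depends on $(v,u)$ only through $v+\sigma u$. It is thus annihilated by all the derivatives

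$$D_k:=\partial_{v_k}-\sigma^{-1}\partial_{u_k}.$$

*Step 2: A positive semidefinite kernel.* We define

$$P_{jk}:=\frac{(\Gamma-1)_{jk}}{\sqrt{\Gamma_{jj}\Gamma_{kk}}},\qquad\Phi_{jk}:=-\ln\big(1-|P_{jk}|^2\big)=\sum_{n\ge1}\frac{|P_{jk}|^{2n}}n.$$

By (4.2), $P$ is positive semidefinite, with $P_{kk}=1-1/\Gamma_{kk}\in[0,1)$. In particular $|P_{jk}|<1$. By the Schur product theorem, each matrix $(|P_{jk}|^{2n})_{j,k}$ is positive semidefinite, and so is $\Phi$. On the diagonal, $1-P_{kk}^2\ge1-P_{kk}$ gives

$$\Phi_{kk}\le\ln\Gamma_{kk}. \tag{4.3}$$

Write $\Gamma_S$ for the principal submatrix indexed by $S$. For $j\ne k$ we have

$$\Phi_{jk}=\ln\Gamma_{jj}+\ln\Gamma_{kk}-\ln\det\Gamma_{\{j,k\}}. \tag{4.4}$$

*Step 3: The mixed derivative.* Since $\Gamma^{-1}=AM^{-1}A^*$, Jacobi's identity for complementary minors reads

$$\det\Gamma_S=\det\Gamma\cdot\det(\Gamma^{-1})_{S^c}=\frac{\det M}{|\det A|^2}\,\det\big(AM^{-1}A^*\big)_{S^c}.$$

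The last submatrix involves only $M$ and the rows of $A$ indexed by $S^c$, while $v_k$ enters $A$ only in row $k$. Hence

$$\ln\det\Gamma_S=-2\ln|\det A|+F_S,\qquad\text{where }D_kF_S=0\text{ for }k\in S.$$

Inserting this into (4.4) gives $\Phi_{jk}=-2\ln|\det A|+F_{\{j\}}+F_{\{k\}}-F_{\{j,k\}}$. The operator $D_jD_k$ annihilates the last three terms. We also have $D_k\ln|\det A|=\operatorname{Re}G_{kk}$ and $D_jG_{kk}=-G_{kj}G_{jk}$. Consequently,

$$D_jD_k\Phi_{jk}=2\operatorname{Re}(G_{jk}G_{kj})\qquad\text{for }j\ne k. \tag{4.5}$$

*Step 4: Integration by parts.* We introduce the charges

$$q_k:=-\frac{\varrho_k'}{\varrho_k}(v_k)+\frac1\sigma\,\frac{\chi'}{\chi}(u_k).$$

They satisfy $\mathbb E[D_kF]=\mathbb E[q_kF]$ for bounded smooth $F$ with bounded derivatives. Since $\int|\chi'/\chi|^4\chi=1280<6^4$, we have $\mathbb E[q_k^4]^{1/4}\le7/\sigma$.

The matrix $\Gamma=2(1+\sigma UG)^*(1+\sigma UG)+2\sigma^2G^*G$ and all its derivatives are bounded functions of $(v,u)$, because $\|G\|\le1/\eta$. As $\Gamma\ge1$, the same is true of (4.4). We may therefore integrate by parts twice. Positivity of $\Phi$, together with (4.3) and (4.5), yields

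$$0\le\sum_{j,k}\mathbb E[q_jq_k\Phi_{jk}]\le2\sum_{j\ne k}\operatorname{Re}\mathbb E[G_{jk}G_{kj}]+\sum_k\mathbb E[q_k^2\ln\Gamma_{kk}].$$

To bound the last sum we use the Cauchy–Schwarz inequality, concavity of $t\mapsto\ln^2(e+t)$ on $[0,\infty)$, and (4.1)–(4.2):

$$\frac1N\sum_k\mathbb E[q_k^2\ln\Gamma_{kk}]\le\frac{49}{\sigma^2}\ln\Big(e+\frac1N\sum_k\mathbb E[\Gamma_{kk}]\Big)\le\frac{49}{\sigma^2}\ln(7+6x).$$

This proves (3.1).

A single integration by parts gives $\mathbb E[G_{kk}^2]=\mathbb E[(\varrho_k'/\varrho_k)(v_k)\,G_{kk}]$. Thus (3.2) follows from the Cauchy–Schwarz inequality and (4.1).

*Step 5: Proof of (ii).* We have $y'(\eta)=N^{-1}\operatorname{Re}\mathbb E[\operatorname{Tr}G^2]$ and $\ln(7+6x)\le2+\sqrt x$. Part (i) therefore implies

$$y'\ge-\frac{50}{\sigma^2}-\frac{26}\sigma\sqrt{\frac y\eta}.$$

The positive function $Y(\eta):=y(\eta)+50\eta/\sigma^2$ then obeys $(\sqrt Y)'\ge-13/(\sigma\sqrt\eta)$. Integrating from $\varepsilon$ to $\eta$, we obtain

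$$\sqrt{y(\varepsilon)}\le\sqrt{Y(\eta)}+26\sqrt\eta/\sigma\le\sqrt{y(\eta)}+34\sqrt\eta/\sigma.\qquad\square$$

### 4.2. Proof of Corollary 3.3

Let $z=E+i\eta$ and $V=\operatorname{diag}(\omega)$. Put $B:=|K-z|^{-1/2}$ and $X:=\lambda BVB$. Then $\mathbb E[\operatorname{Tr}X^2]=N\lambda^2g(z)^2$. By the spectral theorem we can write $X=X_1+X_2$ with Hermitian summands such that $\|X_1\|\le1/2$ and $\operatorname{rank}X_2\le4\operatorname{Tr}X^2$.

The matrix $W:=B(K-z)B$ is unitary. The Hermitian matrix $K+B^{-1}X_1B^{-1}$ has the resolvent $B(W+X_1)^{-1}B$ at $z$. The trace of this resolvent has modulus at most $2\operatorname{Tr}B^2\le2Ng(z)$. The resolvent differs from $(K+\lambda V-z)^{-1}$ by a matrix of norm at most $2/\eta$ and rank at most $\operatorname{rank}X_2$. Hence

$$N^{-1}\mathbb E\big[\operatorname{Im}\operatorname{Tr}(K+\lambda V-z)^{-1}\big]\le2g(z)+8\lambda^2g(z)^2/\eta.$$

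Now (3.3) gives $n(E)\le C\big(g(z)+\lambda^2g(z)^2/\eta+\eta/\lambda^2\big)$ for a.e. $E$ and all $\eta>0$. We apply this with $\eta+\lambda^2g(E+i\eta)$ in place of $\eta$. Since $g(E+i\eta)$ decreases in $\eta$, the claim follows. $\square$

## 5. Proofs of the results from Section 3.2

Throughout this section $I$ is admissible, and

$$p:=7d,\qquad\gamma:=\frac1{9p}=12\kappa.$$

Constants depend only on $d$, $\rho$ and $I$. We assume that $\lambda$ is sufficiently small, since otherwise Theorem 3.5(i) follows from (2.1). We write $\|\cdot\|_q$ for the norm of $\ell^q(\mathbb Z^d)$.

Lemma A.1 provides a neighbourhood $I'$ of $I$ such that

$$\|G^0(z)e_0\|_p\le C,\qquad|m_0(z)-m_0(z')|\le C|z-z'|^{1/2} \tag{5.1}$$

for all $z,z'\in I'+i(0,1]$.

### 5.1. The resolvent just below the scale $\lambda^2$

The following lemma supplies the first term on the right-hand side of (3.3). For Gaussian potentials and non-critical energies, stronger estimates are due to Black, Drogin and Hernández [BDH]. The strategy of the proof, including the use of matrix concentration, is theirs. We give the details because we need general single-site laws and, for $d\ge3$, all energies.

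**Lemma 5.1.** *For $E\in I$ and $\lambda^{2+\gamma}\le\eta\le\lambda^2$,*

$$\mathbb E\big[|G_{00}(E+i\eta)-m_0(E+i0)|^2\big]^{1/2}\le C\lambda^\gamma.$$

*The same bound holds for $G^L_{00}$ if $L\ge\lambda^{-4}$.*

*Proof.* Let $z:=E+i\eta$, $G:=G(z)$ and $m:=m(z)$.

*Step 1: An a priori bound.* We claim that $Z:=1+\|Ge_0\|_{2p}$ satisfies

$$\mathbb E[Z^n]^{1/n}\le C_n\lambda^{-3\gamma}\qquad\text{for every }n\in\mathbb N. \tag{5.2}$$

Put $\eta_0:=\lambda^{2-\gamma}$, $z_0:=E+i\eta_0$ and $B:=|H_0-z_0|^{-1/2}$. The functional calculus gives

$$B^2\le2+5\int_{\eta_0}^1\frac{ds}s\,\operatorname{Im}G^0(E+is).$$

By (5.1) and Young's inequality, $\operatorname{Im}G^0(E+is)$ is uniformly bounded from the dual of $\ell^{2p}$ to $\ell^{2p}$. Hence

$$\|Be_k\|_2^2\le\|B\|_{2\to2p}^2\le C|\ln\lambda|. \tag{5.3}$$

Let $\widetilde V$ be the restriction of $V$ to $\{|k|\le\lambda^{-4}\}$. We write $X:=\lambda B\widetilde VB=\sum_k\omega_kX_k$ with $X_k:=\lambda|Be_k\rangle\langle Be_k|$. These operators act on a space of dimension $D\le C\lambda^{-4d}$, and

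$$\Big\|\sum_kX_k^2\Big\|\le C\lambda^2|\ln\lambda|\,\|B\|^2\le C\lambda^\gamma|\ln\lambda|.$$

By (V1), $\mathbb E[e^{t\omega_kX_k}]\le e^{c_0t^2X_k^2}$ for all real $t$. Under this condition, the matrix Laplace transform bound [Tr, Sect. 3] gives

$$\mathbb P\big[\|X\|\ge s\big]\le2D\exp\Big(-\frac{s^2}{4c_0\|\sum_kX_k^2\|}\Big).$$

Thus $\|X\|\le1/2$ outside an event whose probability is smaller than any power of $\lambda$. On that exceptional event we simply use $Z\le1+1/\eta$.

Suppose $\|X\|\le1/2$, and let $\widetilde G$ be the resolvent of $H_0+\lambda\widetilde V$. As in Section 4.2, $\widetilde G(z_0)=BSB$ with $\|S\|\le2$. The identity

$$\widetilde G(z)=\widetilde G(z_0)+(z-z_0)\,\widetilde G(z_0)\big(1+(z-z_0)\widetilde G(z)\big)\widetilde G(z_0)$$

and the bound $\|B\|^2\le1/\eta_0$ show that $\widetilde G(z)=BS'B$ with $\|S'\|\le10\eta_0/\eta\le10\lambda^{-2\gamma}$. So (5.3) yields $\|\widetilde G(z)e_0\|_{2p}\le C\lambda^{-3\gamma}$.

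Finally, the resolvent equation and (2.2) give

$$\|(G-\widetilde G(z))e_0\|_2\le2\eta^{-2}\sum_{|k|>\lambda^{-4}}|\omega_k|\,e^{-c\eta|k|}.$$

Every moment of the right-hand side is bounded uniformly in $\lambda$, because $\eta\ge\lambda^3$. This proves (5.2).

*Step 2: The variance.* Let $G^{(k)}$ be the resolvent after $\omega_k$ has been replaced by an independent copy $\omega_k'$, and set $\Delta_k:=(\omega_k-\omega_k')^2/2$. Then

$$G_{j0}-G^{(k)}_{j0}=-\lambda(\omega_k-\omega_k')\,G^{(k)}_{jk}G_{k0}. \tag{5.4}$$

We apply the Efron–Stein inequality. Using the symmetry of the resolvent, exchangeability of $\omega_k$ and $\omega_k'$, and translation invariance, we get

$$\mathbb E|G_{00}-m|^2\le\lambda^2\sum_k\mathbb E\big[\Delta_k|G_{k0}|^4\big]=\lambda^2\,\mathbb E\big[\Delta_0\|Ge_0\|_4^4\big].$$

The Ward identity gives $\|Ge_0\|_2^2=\operatorname{Im}G_{00}/\eta\le Z/\eta$. By Hölder's inequality,

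$$\|Ge_0\|_4^4\le\|Ge_0\|_2^{2(p-2)/(p-1)}\,\|Ge_0\|_{2p}^{2p/(p-1)}\le Z^4\eta^{-1+1/p}.$$

Together with (5.2), this yields

$$\mathbb E|G_{00}-m|^2\le C\lambda^{-12\gamma}\lambda^{-\gamma}\lambda^{2/p}=C\lambda^{5\gamma}. \tag{5.5}$$

*Step 3: The mean.* Put $w:=z+\lambda^2m$. By (5.2), $|w-E|\le C\lambda^{2-3\gamma}$, so (5.1) applies at $w$. The resolvent equation gives

$$m-m_0(w)=-\sum_kG^0_{0k}(w)\,\mathbb E\big[(\lambda\omega_k+\lambda^2m)G_{k0}\big].$$

Exchangeability and (5.4) with $j=k$ imply

$$\mathbb E[\omega_kG_{k0}]=-\lambda\,\mathbb E\big[\Delta_kG^{(k)}_{kk}G_{k0}\big],$$

$$\mathbb E[(\Delta_k-1)G_{k0}]=\tfrac12\mathbb E[(\omega_k^2-1)G_{k0}]=-\tfrac\lambda2\,\mathbb E\big[\Delta_k(\omega_k+\omega_k')G^{(k)}_{kk}G_{k0}\big].$$

Hence $\mathbb E[(\lambda\omega_k+\lambda^2m)G_{k0}]=-\lambda^2\mathbb E[R_kG_{k0}]$, where

$$R_k:=\Delta_k\Big(G^{(k)}_{kk}-m-\tfrac\lambda2\,m\,(\omega_k+\omega_k')\,G^{(k)}_{kk}\Big).$$

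The probability that $\Delta_k>\lambda^{-\gamma}$ is smaller than any power of $\lambda$. Therefore (5.2) and (5.5) give $\mathbb E[|R_k|^2]^{1/2}\le C\lambda^{3\gamma/2}$. We now use the Cauchy–Schwarz inequality and the Ward identities for $G^0(w)$ and $G$:

$$|m-m_0(w)|\le C\lambda^{2+3\gamma/2}\Big(\frac{\operatorname{Im}m_0(w)}{\operatorname{Im}w}\cdot\frac{\operatorname{Im}m}\eta\Big)^{1/2}\le C\,\frac{\lambda^{1+3\gamma/2}}{\sqrt\eta}\le C\lambda^\gamma.$$

The second inequality uses $\operatorname{Im}w\ge\lambda^2\operatorname{Im}m$. Combined with (5.1) and (5.5), this proves the lemma on $\mathbb Z^d$.

For $L\ge\lambda^{-4}$, the geometric resolvent equation and (2.2) give $|G^L_{00}-G_{00}|\le CL^{d-1}\eta^{-2}e^{-c\eta L/4}\le C\lambda$. This proves the last assertion. $\square$

### 5.2. Proof of Theorem 3.5(i)

If $\sigma(\rho)>0$, then (3.5) follows at once from (3.4) and Lemma 5.1 with $\eta=\lambda^{2+\gamma}$. To cover densities with jumps, we apply Theorem 3.1 to a random subset of the sites. We fix $L\ge\lambda^{-4}$ and set $\delta:=\lambda^{\gamma/6}$.

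Let $\underline\rho$ be the step function which equals the infimum of $\rho$ on each interval $(j\delta,(j+1)\delta)$, $j\in\mathbb Z$. Put

$$\theta(v):=\min\{1,\delta^{-2}\operatorname{dist}(v,\delta\mathbb Z)\},\qquad\rho_\delta:=\underline\rho\,\theta^4.$$

Then $\rho_\delta\le\rho$, and $\rho_\delta$ is locally Lipschitz continuous. By (V2), $\int\rho_\delta\ge1-C\delta$. Moreover,

$$\int|\rho_\delta'/\rho_\delta|^4\rho_\delta=256\int\underline\rho\,|\theta'|^4\le512\,\delta^{-7}.$$

Thus the normalisation of $\rho_\delta$ has width at least $\delta^2$ when $\lambda$ is small.

Given $\omega$, we declare each site $k$ *active*, independently, with probability $\rho_\delta(\omega_k)/\rho(\omega_k)$. Let $\mathcal A$ be the set of active sites. A site is inactive with probability at most $C\delta$. Conditionally on $\mathcal A$, the variables $\lambda\omega_k$ are independent, and those with $k\in\mathcal A$ have width at least $\lambda\delta^2$.

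For a random set $\mathcal B$ of sites, let $n_{\mathcal B}$ be the density of the measure $J\mapsto L^{-d}\,\mathbb E[\operatorname{Tr}(1_{\mathcal B}1_J(H_L))]$.

**Lemma 5.2.** *Let $\mathcal B\subseteq\mathcal A$ be determined by $\mathcal A$, and let $\eta,\eta'>0$. Then for a.e. $E$,*

$$\sqrt{\pi n_{\mathcal B}(E)}\le\sqrt{\min\{Y_1,Y_2\}}+\frac{34\sqrt\eta}{\lambda\delta^2},$$

*where $Y_1:=\operatorname{Im}m_L(E+i\eta)$ and*

$$Y_2:=\frac{2\eta'}\eta\operatorname{Im}m_L(E+i\eta')+\frac{2\eta}{\eta'}\,L^{-d}\,\mathbb E\big[\operatorname{Tr}\big(1_{\mathcal B}\operatorname{Im}G^L(E+i\eta')\big)\big].$$

*Proof.* We condition on $\mathcal A$ and on $(\omega_k)_{k\notin\mathcal B}$. For $0<\varepsilon<\eta$, the Schur complement formula gives

$$T_\varepsilon:=1_{\mathcal B}\,G^L(E+i\varepsilon)\,1_{\mathcal B}=(K_\varepsilon+\lambda V|_{\mathcal B}-i\varepsilon)^{-1}\quad\text{on }\ell^2(\mathcal B).$$

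Here $K_\varepsilon$ is fixed by the conditioning, and $\operatorname{Im}K_\varepsilon\le0$.

We apply (3.3) with $K=K_\varepsilon$ and multiply by $(|\mathcal B|/L^d)^{1/2}\le1$. Minkowski's inequality in the remaining random variables then yields

$$\big(L^{-d}\mathbb E[\operatorname{Im}\operatorname{Tr}T_\varepsilon]\big)^{1/2}\le\Big(L^{-d}\mathbb E\Big[\operatorname{Im}\operatorname{Tr}\frac{T_\varepsilon}{1-i(\eta-\varepsilon)T_\varepsilon}\Big]\Big)^{1/2}+\frac{34\sqrt\eta}{\lambda\delta^2}.$$

Now let $\varepsilon\downarrow0$. The left-hand side tends to $\sqrt{\pi n_{\mathcal B}(E)}$ for a.e. $E$. The matrix on the right has norm at most $1/\eta$, and $E$ is almost surely not an eigenvalue of $H_L$. By dominated convergence, the expectation on the right tends to $\mathbb E[\sum_jf(s_j)]$. Here $f(s):=\eta s^2/(1+\eta^2s^2)$, and $s_1\ge s_2\ge\dots$ are the singular values of $1_{\mathcal B}(H_L-E)^{-1}1_{\mathcal B}$.

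The function $f$ is increasing, and compression does not increase singular values. Hence $\sum_jf(s_j)\le\operatorname{Im}\operatorname{Tr}G^L(E+i\eta)$. This gives the bound with $Y_1$.

For the other bound, let $\Pi:=1_{[E-\eta',E+\eta']}(H_L)$ and $R:=(1-\Pi)(H_L-E)^{-1}$. Then $s_{j+\operatorname{Tr}\Pi}$ is at most the $j$-th singular value of $R1_{\mathcal B}$. Since $f(s)\le\min\{1/\eta,\eta s^2\}$, we get

$$\sum_jf(s_j)\le\eta^{-1}\operatorname{Tr}\Pi+\eta\operatorname{Tr}(1_{\mathcal B}R^2).$$

It remains to note that $\Pi\le2\eta'\operatorname{Im}G^L(E+i\eta')$ and $R^2\le(2/\eta')\operatorname{Im}G^L(E+i\eta')$. $\square$

We return to the theorem and choose $\eta':=\lambda^{2+\gamma}$ and $\eta:=\eta'\delta^{-1/2}$. Both lie in the range of Lemma 5.1, and $\sqrt\eta/(\lambda\delta^2)=\delta^{3/4}$.

*The active sites.* Lemma 5.1 gives $Y_1\le\pi n_0(E)+C\lambda^\gamma$. Lemma 5.2 with $\mathcal B=\mathcal A$ therefore yields

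$$n_{\mathcal A}\le n_0+C\delta^{3/4}\qquad\text{a.e. on }I. \tag{5.6}$$

*Active sites near inactive ones.* Let $r:=12/\gamma\in\mathbb N$, so that $\delta^r=\lambda^2$. Let $\mathcal A'$ be the set of active sites within distance $2r$ of an inactive site. Then $\mathbb P[0\in\mathcal A']\le C\delta$, and Lemma 5.1 implies

$$\mathbb E\big[1_{\{0\in\mathcal A'\}}\operatorname{Im}G^L_{00}(E+i\eta')\big]\le C\delta+C\lambda^\gamma\le C\delta.$$

By translation invariance, $Y_2\le C\delta^{1/2}$ for $\mathcal B=\mathcal A'$. Hence

$$n_{\mathcal A'}\le C\delta^{1/2}\qquad\text{a.e. on }I. \tag{5.7}$$

*The inactive sites.* We control these by unique continuation. Consider the disjoint sets

$$S_j:=\{x:\ x_1\in\{2j-1,2j\},\ |x|\le2j\},\qquad j=1,\dots,r.$$

Let $\Omega_0$ be the event that every $S_j$ contains an inactive site, or that $|\lambda\omega_x|>1$ for some $x$ with $0<|x|\le2r$. This event is independent of $\omega_0$, and $\mathbb P[\Omega_0]\le C\delta^r+C\lambda^2\le C\lambda^2$.

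Let $\psi$ be an eigenfunction of $H_L$ with eigenvalue in $I$. The eigenvalue equation at $x+(1,0,\dots,0)$ expresses $\psi(x)$ through nearby values of $\psi$ whose first coordinate is $x_1+1$ or $x_1+2$. By iteration, $\psi(0)$ is a linear combination of the values of $\psi$ on $S_j$, for each $j\le r$. Outside $\Omega_0$ the coefficients are bounded by a constant.

If the origin is inactive and $\Omega_0$ does not occur, then some $S_j$ is contained in $\mathcal A'$. Consequently,

$$1_{\{0\notin\mathcal A\}}|\psi(0)|^2\le C\sum_{|x|\le2r}1_{\{x\in\mathcal A'\}}|\psi(x)|^2+1_{\Omega_0}|\psi(0)|^2.$$

We sum over the eigenvalues in a Borel set $J\subseteq I$ and take expectations. The event $\Omega_0$ is determined by the sites other than the origin. By (2.1), the last term therefore contributes at most $\|\rho\|_\infty\lambda^{-1}\mathbb P[\Omega_0]\,|J|\le C\lambda|J|$. Translation invariance now gives

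$$n_{\mathcal A^c}\le Cn_{\mathcal A'}+C\lambda\qquad\text{a.e. on }I. \tag{5.8}$$

Since $n_{\lambda,L}=n_{\mathcal A}+n_{\mathcal A^c}$ and $\delta^{1/2}=\lambda^\kappa$, the bounds (5.6)–(5.8) prove (3.6). The limit $L\to\infty$ gives (3.5). $\square$

### 5.3. Proof of Theorem 3.5(ii)

Only the lower bound remains to be shown. We write $y(E,\eta):=\operatorname{Im}m(E+i\eta)$ and set

$$\eta_*:=\lambda^{2+\gamma},\qquad\eta_1:=\exp(-\lambda^{-\gamma/8}).$$

Let $\widetilde I$ be an admissible interval containing $I$ in its interior. We use Lemma 5.1 on a slightly larger admissible interval. The inequalities (3.1)–(3.3) hold for $H_L-E$ with $\sigma=\lambda\sigma(\rho)$, and they pass to the limit $L\to\infty$. In particular, (3.3) and Lemma 5.1 give $y(E,\eta)\le C$ for $E\in\widetilde I$ and $0<\eta\le\lambda^2$.

*Step 1: Descent to the scale $\eta_1$.* The function

$$h(z):=\operatorname{Re}\big(m'(z)-\mathbb E[G_{00}(z)^2]\big)$$

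is harmonic in the upper half-plane. By (3.1) and $y\le1/\eta$, there is $b=C\lambda^{-2-\gamma/8}$ such that $h+b\ge0$ on the half-plane $\operatorname{Im}z>\eta_1/2$.

Let $E\in\widetilde I$. By Lemma 5.1 and (5.1), we have $|m-m_0(E+i0)|\le C\lambda^\gamma$ on the disc of radius $\eta_*$ about $E+2i\eta_*$. Cauchy's estimate gives $|m'(E+2i\eta_*)|\le C\lambda^{-2}$. Lemma 5.1 also bounds $\mathbb E|G_{00}|^2$ at this point, so $(h+b)(E+2i\eta_*)\le Cb$.

For a non-negative harmonic function $u$ on the upper half-plane, $t\mapsto t\,u(E+it)$ is non-decreasing. Applying this to $h+b$ on the shifted half-plane, we obtain

$$h(E+i\eta)\le Cb\,\eta_*/\eta\qquad\text{for }\eta_1\le\eta\le2\eta_*.$$

Now $\partial_\eta y=h+\operatorname{Re}\mathbb E[G_{00}^2]$, and (3.2) bounds the last term by $C\lambda^{-1}\eta^{-1/2}$. Integration in $\eta$ gives

$$y(E,\eta_1)\ge y(E,2\eta_*)-Cb\,\eta_*|\ln\eta_1|-C\sqrt{\eta_*}/\lambda\ge\pi n_0(E)-C\lambda^{\gamma/2}. \tag{5.9}$$

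*Step 2: Descent to the real axis.* By (3.4), the function

$$F(E):=y(E,\eta_1)-\pi n_\lambda(E)+C\sqrt{\eta_1}/\lambda$$

is non-negative a.e. on $\widetilde I$ if $C$ is large enough. Choose a smooth function $\varphi$ with $1_I\le\varphi\le1_{\widetilde I}$.

The function $y(\,\cdot\,,\eta_1)$ is the Poisson integral of $\pi n_\lambda$. The Poisson integral of $\varphi$ at height $\eta_1$ differs from $\varphi$ by at most $C\eta_1$, uniformly on $\mathbb R$. Since $n_\lambda$ is a probability density, it follows that

$$\int_IF\le\int\varphi F\le C\sqrt{\eta_1}/\lambda.$$

By Markov's inequality, $F\le\lambda$ on $I$ outside a set of measure at most $C\lambda^{-2}\sqrt{\eta_1}$. This is at most $\exp(-\lambda^{-\kappa})$ for small $\lambda$, because $\kappa<\gamma/8$. Outside this set, (5.9) gives $n_\lambda\ge n_0-C\lambda^{\gamma/2}$. $\square$

## 6. Proof of the result from Section 3.3

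*Proof of Corollary 3.7.* Let $J\subseteq I$ be a Borel set. For $v\in\mathbb R$, let $F(v)$ be the expectation of $\langle e_0,1_J(H)e_0\rangle$ with $\omega_0$ set equal to $v$. Then $\int F\rho=\int_Jn_\lambda$, and $\int F=|J|/\lambda$ by (2.1). The Birman–Solomyak formula [BS] gives

$$\int_JdE\,\mathbb E[\xi(E,H,H^\tau)]=\int_0^\tau ds\,\mathbb E\langle e_0,1_J(H^s)e_0\rangle=\int_0^\tau ds\int_{\mathbb R}dv\,\rho(v-s/\lambda)F(v).$$

Since $\sigma(\rho)>0$, the function $\rho^{1/4}$ has a derivative in $L^4$. It is therefore Hölder continuous with exponent $3/4$. By convexity, $(a+b)^4\le(1+t)^3a^4+(1+1/t)^3b^4$ for $a,b,t>0$. With $t=\lambda^\kappa$ and $0\le s\le\lambda^{3/2}$ we obtain

$$\rho(v-s/\lambda)\le(1+7\lambda^\kappa)\,\rho(v)+C\lambda^{3/2-3\kappa}.$$

The double integral is thus at most $\tau\int_J\big((1+7\lambda^\kappa)n_\lambda+C\lambda^{1/2-3\kappa}\big)$. The claim follows from (3.5), because $J$ is arbitrary. $\square$

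## Appendix A. Bounds on the free resolvent

We include the following standard estimates for completeness. They imply (5.1), because $p/6>d$.

**Lemma A.1.** *Every admissible interval has a neighbourhood $I'$ such that, for $z,z'\in I'+i(0,1]$ and $x\in\mathbb Z^d$,*

$$|G^0_{x0}(z)|\le C(1+|x|)^{-1/6},\qquad|m_0(z)-m_0(z')|\le C|z-z'|^{1/2}.$$

*Proof.* *Case $d\ge3$.* In terms of Bessel functions,

$$G^0_{x0}(z)=i\int_0^\infty dt\,e^{itz}\prod_{j=1}^di^{x_j}J_{x_j}(2t).$$

For integer $n$ we have $|J_n(t)|\le\min\{1,\,C|t^2-n^2|^{-1/4}\}$. For $t>|n|$, see [Wa, §13.74]. For $t<|n|$, this follows from the van der Corput bounds $|J_n(t)|\le C\min\{(|n|-t)^{-1},|n|^{-1/3}\}$.

Hence $\|J_n\|_{L^3(0,\infty)}\le C(1+|n|)^{-1/6}$. We apply Hölder's inequality to three of the factors, including one with $|x_j|=|x|$, and bound the others by one. This gives the first estimate. The second follows from $|J_0(2t)|^d\le C(1+t)^{-3/2}$.

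*Case $d=2$.* Choose a bounded neighbourhood $I'$ and a function $\varphi\in C_c^\infty(\mathbb R\setminus\{0,\pm4\})$ which equals one near the closure of $I'$. The operator $(1-\varphi)(H_0)G^0(z)$ has a symbol that is smooth uniformly in $z$, so its kernel satisfies both estimates.

Let $\epsilon(k):=-2\cos k_1-2\cos k_2$. The remaining part of $G^0_{x0}$ is the Stieltjes transform of

$$f_x(E):=\frac{\varphi(E)}{(2\pi)^2}\int_{\{\epsilon=E\}}\frac{e^{ik\cdot x}}{|\nabla\epsilon(k)|}\,ds(k).$$

The curvature of the level curve is a non-zero multiple of $E(1-\cos k_1\cos k_2)$. It does not vanish for $E\in\operatorname{supp}\varphi$. Stationary phase therefore gives $\|f_x\|_\infty\le C(1+|x|)^{-1/2}$, and differentiation gives $\|f_x'\|_\infty\le C(1+|x|)$.

By interpolation, the $C^{1/6}$ norm of $f_x$ is at most $C(1+|x|)^{-1/4}$. This norm bounds the Stieltjes transform, which proves the first estimate. The second holds because $f_0$ is smooth. $\square$
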